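\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Map}{Map}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\wt}{\widetilde}
\newcommand{\m}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\Sm}{\mathrm{Sm}/k}
\newcommand{\plim}{\mathop{\text{``lim''}}}

\begin{document}

\title{Crystalline cohomology and stable motivic homotopy theory}
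\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p>0$. Integral crystalline cohomology of smooth proper varieties is extended to a symmetric monoidal realization functor on the whole of $SH(k)$, without resolution of singularities and without inverting $p$. As an application, all varieties over $k$ acquire an integral $p$-adic cohomology with compact supports satisfying the K\"unneth formula. The main ingredient is a K\"unneth formula for bounded differential forms on Berkovich spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a field $k$ of characteristic $p>0$, comparisons of the stable motivic homotopy category $SH(k)$ with classical categories usually require inverting $p$. For algebraically closed $k$, Garkusha~\cite{G} recovers $SH[1/p]$ from modules over a ring spectrum of framed correspondences. The full faithfulness theorem behind his result can be proved with the \'etale realization functor~\cite{Z}. That functor has no $p$-primary part, because \'etale descent and homotopy invariance together make $p$ invertible. Bachmann and Hopkins~\cite{BH} have recently determined the motivic Steenrod algebra and the motivic stable stems at $p$. To study arbitrary varieties at $p$, one also wants a realization functor in place of the \'etale one.

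The natural candidate is crystalline cohomology. It is not homotopy invariant on open varieties, and the usual remedy is to take logarithmic cohomology of a normal crossings compactification. Ertl, Shiho and Sprang~\cite{ESS} do this assuming resolution of singularities, and Merici~\cite{Me} proves the K\"unneth formula for their theory under such an assumption. Annala, Hoyois and Iwasa~\cite{AHI} construct unconditionally a homotopy invariant theory that agrees with logarithmic crystalline cohomology when a projective normal crossings compactification exists. However, a realization functor must satisfy the K\"unneth formula for all varieties. As far as we know, this has been available only through good compactifications or duality, and smooth varieties are known to be dualizable in $SH(k)$ only after inverting $p$.

In this paper we construct, for every perfect field $k$ of characteristic $p$, a symmetric monoidal colimit preserving functor
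\[
R:SH(k)\longrightarrow\widehat D(W)
\]
to the $p$-complete derived category of the Witt vectors of $k$. It takes a smooth proper variety to the dual of its crystalline cohomology. See Theorem~\ref{main} for details. As an application, we obtain an integral $p$-adic cohomology with compact supports for all varieties. It satisfies excision and the K\"unneth formula, and it satisfies Poincar\'e duality on smooth varieties (Corollary~\ref{theory}).

The construction uses no compactification. We take the cohomology of differential forms of norm $<a$ on compact subsets of the Berkovich space of $X$, where $k$ has the trivial absolute value. Then we let the compact subset grow and let $a$ decrease to $1$. This amounts to allowing poles of arbitrarily small order at infinity. The K\"unneth formula becomes a statement about the tensor product of two valued fields (Theorem~\ref{kunneth}). These fields may have defect, which is the obstacle to local uniformization. We remove the defect by passing to an ultrapower. We then use Taylor expansions to show that the failure of the formula commutes with base change along Frobenius. This reduces the question to perfect rings.

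The norm on forms is Temkin's K\"ahler seminorm~\cite{T}. For functions, our computation on a disc goes back to Bartenwerfer and van der Put (see~\cite{P}). Merici, Rülling and Saito~\cite{MRS} use cohomology of bounded functions to produce homotopy invariant lattices. Ultrapowers are used to tame valued fields by Jahnke and Kartas~\cite{JK}. We also rely on the results of Gabber and Ramero on cotangent complexes~\cite{GR} and on Scholze's acyclicity theorem~\cite{S}.

One expected property is not proved here. We show that the cohomology groups are finitely generated modulo torsion of bounded exponent (Corollary~\ref{lattice}), but not that this torsion is finitely generated. In particular, we do not prove that every smooth variety is dualizable in $SH(k)$.

\subsubsection*{Notation}
Derived categories are regarded as $\infty$-categories, and tensor products of complexes are derived. Algebras are commutative.

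\medskip
\begin{tabular}{l|l}
$k$ & a perfect field of characteristic $p>0$, trivially valued\\
$W$, $W_n$ & the Witt vectors of $k$ and the quotient $W/p^n$\\
variety & a separated $k$-scheme of finite type\\
$\Sm$ & the category of smooth varieties\\
valued field & a field over $k$ with a real absolute value trivial on $k$\\
$\Omega^j$, $L\Omega^j$ & differential forms over $k$ and their derived functors
\end{tabular}

\section{Filtered algebras and differential forms}

We grade by the multiplicative group $\bb R_+$ of positive reals and call the degrees \emph{weights}. Inside the group algebra of $\bb R_+$, with basis $\tau_a$, put
\[
\Lambda=\bigoplus_{a\geq1}k\tau_a,\quad \m=\bigoplus_{a>1}k\tau_a,\quad \tau=\tau_2,\quad
\bar\Lambda=\Lambda/\tau,\quad \bar\m=\m/\tau\m .
\]
The ring $\Lambda$ is perfect, so $L\Omega^j$ of a $\Lambda$-algebra can be computed over $\Lambda$. Torsion-free graded $\Lambda$-modules are flat, and $\m\otimes_\Lambda\m=\m$. The module $\bar\m$ is $k$ in weights $1<a\leq2$ and zero in all other weights.

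For a $k$-scheme $X$, let $X^{\an}$ be its Berkovich space~\cite{B1}. A point $x$ is a point of $X$ together with an absolute value on its residue field $k(x)$, trivial on $k$. We write $\cc H(x)$ for the completion of $k(x)$. We write $\cc O$ and $\Omega^j$ for the inverse images on $X^{\an}$ of the corresponding Zariski sheaves. If $X$ is a variety, then $X^{\an}$ is Hausdorff, locally compact, $\sigma$-compact and of finite dimension.

\begin{dfn}
A \emph{filtered algebra} is a $k$-algebra $A$ with an exhaustive increasing filtration by subspaces $A_a$, $a\in\bb R_+$, such that $1\in A_1$ and $A_aA_b\subset A_{ab}$. Its \emph{Rees algebra} is $\wt A=\bigoplus A_a\tau_a$. Its \emph{spectrum} is the compact space
\[
\cc M(A)=\{x\in(\spec A)^{\an}: |f|_x\leq a\text{ for all $a$ and all }f\in A_a\}.
\]
\end{dfn}

The Rees construction identifies filtered algebras with torsion-free graded $\Lambda$-algebras. We use it to define tensor products, filtered colimits, and polynomial algebras $A[z]$ on a variable of a given weight. A valued field $H$ is filtered by its closed balls, and $\cc M(H)$ is a point. The \emph{trivial filtration} on an algebra $A$ is the one with $\wt A=A\otimes_k\Lambda$.

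The \emph{K\"ahler seminorm} of a germ $\eta\in\Omega^j_x$ is
\[
|\eta|_x=\inf\Big\{\max_i|f_{i0}f_{i1}\cdots f_{ij}|_x\ :\ \eta=\sum_if_{i0}\,df_{i1}\wedge\cdots\wedge df_{ij},\ f_{il}\in\cc O_x\Big\}.
\]
It is upper semicontinuous in $x$. It depends only on the image of $\eta$ in $\Omega^j_{k(x)}$, since the kernel of this map is spanned by terms with some $|f_{il}|_x=0$. The germs of seminorm $<a$ form a subsheaf $\Omega^j_{<a}$. Put
\[
\Omega^j_<=\bigoplus_a\Omega^j_{<a}\tau_a,\qquad
\omega^j=\Omega^j_</\tau=\bigoplus_a\Omega^j_{<a}/\Omega^j_{<a/2},\qquad \omega=\bigoplus_j\omega^j .
\]
Then $\omega$ is a sheaf of flat non-unital $\bar\Lambda$-algebras. Its stalk at $x$ depends only on the valued field $k(x)$, and we denote it by $\omega(k(x))$.

\begin{lem}\label{field}
For a valued field $H$ one has $\bar\m\otimes_\Lambda L\Omega^j_{\wt H}\simeq\omega^j(H)$. If $H\subset H'$ is dense, then $\omega(H)=\omega(H')$.
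\end{lem}

\begin{proof}
The quotient $\wt H/\m\wt H$ is a graded field and a domain. Every non-zero element of $\wt H$ is some $\tau_c$ times an element outside $\m\wt H$. Hence the localization $V$ of $\wt H$ at $\m\wt H$ is a valuation ring. By~\cite[Theorem~6.5.8, Corollary~6.5.21]{GR}, the cotangent complex of a valuation ring over a perfect field is a flat module in degree zero. So $L\Omega^j_V$ is discrete and torsion-free.

Every proper homogeneous ideal lies in $\m\wt H$. Therefore a graded $\wt H$-module vanishes if its localization does. It follows that $L\Omega^j_{\wt H}$ is discrete and torsion-free, so it embeds in $\bigoplus_a\Omega^j_H\tau_a$. Its part of weight $a$ is spanned by the forms $f_0\,df_1\wedge\cdots\wedge df_j$ with $|f_0\cdots f_j|\leq a$. This proves the first claim. The second follows because $\wt H/\tau=\wt{H'}/\tau$.
\end{proof}

\begin{dfn}
For a filtered algebra $A$, put $E^j(A)=R\Gamma(\cc M(A),\omega^j)$ and $E(A)=\bigoplus_jE^j(A)$. Let $C^j(A)$ be the cone of the natural $\wt A$-linear map
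\[
\bar\m\otimes_\Lambda L\Omega^j_{\wt A}\longrightarrow E^j(A).
\]
We call $A$ \emph{acyclic} if $C^j(A)=0$ for all $j$.
\end{dfn}

\begin{lem}\label{formal}
The following statements are true:
\begin{enumerate}
\item $E^j$ and $C^j$ commute with filtered colimits;
\item if $\wt B=\wt A[1/z]$ with $z$ homogeneous, then $C^j(B)=C^j(A)[1/z]$;
\item let $A\to D$ be a map, and let $z=(z_1,\ldots,z_m)$ be homogeneous elements of $\wt A$ that form a regular sequence in $\wt A$ and in $\wt D$. If $\wt A/(z)^n\cong\wt D/(z)^n$ for all $n$, then the map of Koszul complexes $C^j(A)/z\to C^j(D)/z$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
All three statements hold for $L\Omega^j$ of the Rees algebra. In case (3) this is because $L_{\wt D/\wt A}/z=0$ by base change. So it suffices to treat $E^j$.

(1). The spectrum of a filtered colimit is the inverse limit of the spectra, and $\omega$ is the colimit of the inverse images of the sheaves $\omega$. Now use continuity of cohomology for compact spaces.

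(2). Write $z=f\tau_r$. Then $\cc M(B)$ is the closed set $\{|f|=r\}$. The element $z$ acts invertibly on the stalks of $\omega$ on this set, and nilpotently on the other stalks.

(3). Write $z_i=f_i\tau_{r_i}$. Let $U_A\subset\cc M(A)$ and $U_D\subset\cc M(D)$ be the open sets where $|f_i|<r_i$ for all $i$. The Koszul complex $\omega/z$ is exact outside them. Therefore $E(A)/z=R\Gamma_c(U_A,\omega/z)$, and likewise for $D$.

For $x\in U_A$, the map $\wt A\to\wt{\cc H(x)}$ sends $(z)$ into $(\tau_c)$ for some $c>1$. Its target is $\tau_c$-adically complete in each weight, so it extends to $\wt D$. Conversely, if $y\in U_D$ lies over $x$, then approximation modulo $(z)^n$ shows that $k(x)$ is dense in $k(y)$ and that $y$ is this extension. Thus $U_D\to U_A$ is a proper continuous bijection, hence a homeomorphism. It identifies the sheaves $\omega$ by Lemma~\ref{field}.
\end{proof}

\section{Forms on a disc}

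We recall some facts on traces of forms; see~\cite[\S\S16--17]{K} and~\cite[Section~2]{Ru}. A finite field extension $F'/F$ has an $\Omega^*_F$-linear trace $\Tr:\Omega^*_{F'}\to\Omega^*_F$. It is transitive and commutes with separable algebraic base change.

Let $y$ be a closed point of $\bb P^1_F$, with coordinate $s$. Define $\Res_y:\Omega^{j+1}_{F(s)}\to\Omega^j_F$ by $\Res_y(f\,ds\wedge\theta)=\Res_y(f\,ds)\theta$ and $\Res_y(f\theta)=0$, where $\theta\in\Omega_F^*$. The sum of all residues is zero. If $\pi$ is a local equation of $y$ and $\eta$ is regular at $y$, then
\begin{equation}\label{res}
\Res_y(\dlog\pi\wedge\eta)=\Tr_{F(y)/F}\eta(y).
\end{equation}
The norm in Milnor $K$-theory is characterized by the analogous reciprocity law~\cite{BT}, and so $\Tr\circ\dlog=\dlog\circ N$. We write $\partial_y$ both for the tame symbol and for the logarithmic residue $\dlog\pi\wedge\eta\mapsto\eta(y)$.

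The next lemma is needed for valuations of rank two as well. Its proof uses the induction of Bass and Tate~\cite{BT}.

\begin{lem}\label{trace}
Let $F/k$ be a field with a Krull valuation taking values in a divisible ordered group $\Gamma$, written multiplicatively, and let $\gamma\in\Gamma$. Let $N_\gamma\subset\Omega^j_F$ be the subgroup spanned by the forms $g\dlog\sigma$ with $|g|\leq\gamma$ and $\sigma\in K^M_j(F)$. Suppose that $F'/F$ is finite and that $c\in F'$ satisfies $|c|\leq\gamma$ for every extension of the valuation. Then
\[
\Tr(c\dlog\sigma)\in N_\gamma\quad\text{for all }\sigma\in K^M_j(F').
\]
\end{lem}

\begin{proof}
Let $V$ be the valuation ring and $V^h$ its henselization. The value group is unchanged and $\Omega_{V^h}=\Omega_V\otimes_VV^h$. So $N_\gamma$ commutes with this faithfully flat base change, and we may assume that $F$ is henselian. Since $\Tr_{F'/F(c)}(c\dlog\sigma)=c\dlog N\sigma$, we may also assume that $F'=F(c)$. We regard $c$ as a closed point of the $s$-line and argue by induction on its degree $n$.

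For $\rho\in K^M_{j+1}(F(s))$, formula~\eqref{res} gives
\[
S(\rho):=\sum_{|s(y)|\leq\gamma}\Res_y(s\dlog\rho)=\sum_{|s(y)|\leq\gamma}\Tr_{F(y)/F}\big(s(y)\dlog\partial_y\rho\big).
\]
Let $\sigma=\{g_1(c),\ldots,g_j(c)\}$ with $\deg g_i<n$. Take $\rho=\{\pi,g_1,\ldots,g_j\}$, where $\pi$ is the minimal polynomial of $c$. One term of $S(\rho)$ is $\Tr(c\dlog\sigma)$, and the other terms lie in $N_\gamma$ by induction. It remains to show that $S(\rho)\in N_\gamma$ for every $\rho$.

As $F$ is henselian, $F(s)^\times$ is generated by constants and by polynomials of two kinds:
\[
s^d+a_1s^{d-1}+\cdots+a_d\ \text{ with }|a_i|\leq\gamma^i,\qquad
1+b_1s+\cdots+b_ds^d\ \text{ with }|b_i|<\gamma^{-i}.
\]
We may suppose that $\rho$ is a symbol with such entries. Constant entries can be pulled out of the residues, so we may omit them. Let $P$ and $Q$ be the products of the entries of the first and of the second kind. Then $S(\rho)$ is the sum of the residues at the zeros of $P$. Write the part of $s\dlog\rho$ containing $ds$ as $ds\wedge\eta/PQ$. Then $S(\rho)$ is the coefficient of $s^{\deg P-1}$ in the remainder of $\eta Q^{-1}$ modulo $P$.

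Regard the coefficients of the entries as independent variables, and put $\deg s=1$, $\deg a_i=i$, $\deg b_i=-i$. The resultant $u$ of $P$ and $Q$ has degree $0$. The computation above takes place over $k[a_*,b_*,1/u]$ and yields a form of degree $1$. Hence $S(\rho)$ is a $k$-linear combination of terms $u^{-e}m_0\,dm_1\wedge\cdots\wedge dm_j$, where the $m_i$ are monomials of total degree $1$. In $F$ we have $|u|=1$ and $|m_0\cdots m_j|\leq\gamma$. So each term lies in $N_\gamma$.
\end{proof}

\begin{prop}\label{vanish}
Let $H$ be a complete valued field and let $\bb B=\cc M(H[z])$ be the closed disc of radius $r$. Then $H^i(\bb B,\Omega^j_{<a})=0$ for all $i>0$, all $j$ and all $a$.
\end{prop}

\begin{proof}
Put $\cc F=\Omega^j_{<a}$. Recall that $\bb B$ is a compact tree~\cite[Section~4.2]{B1}. Consider the images $D\subset\bb B$ of the open discs $\{|z-\alpha|<\rho\}$, where $\alpha$ is algebraic over $H$, $|\alpha|\leq r$ and $0<\rho\leq r$. Each $D$ has a single boundary point $\xi_D$, and $k(\xi_D)=H(z)$. Any two of these sets are nested or disjoint. Given two distinct points, there is a $D$ that contains one of them and whose closure misses the other.

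A finite family $\Sigma$ of these sets cuts $\bb B$ into closed pieces, namely $\bb B\setminus\bigcup_\Sigma D$ and the sets $\overline D\setminus\bigcup_{D'\subsetneq D}D'$. There is an exact sequence
\[
0\to\cc F\to\bigoplus_{\text{pieces }Z}\cc F|_Z\to\bigoplus_{D\in\Sigma}\cc F_{\xi_D}\to0 .
\]
By compactness, the pieces refine any given open cover when $\Sigma$ is large. So a class of positive degree dies on all the pieces for some $\Sigma$. Hence $H^i(\bb B,\cc F)=0$ for $i>1$, and $H^1(\bb B,\cc F)$ is generated by the boundaries of germs in the stalks $\cc F_{\xi_D}$. We must write such a germ as a sum of sections of $\cc F$ over $Z_1=\overline D$ and over $Z_2=\bb B\setminus D$. We may suppose that the germ is $f\dlog\sigma$, with $|f|_{\xi_D}<a$ and $\sigma\in K^M_j(H(z))$.

Let $f_2$ be the sum of the principal parts of $f$ at its poles in $D$, and let $f_1=f-f_2$. Then $f_i$ has no poles on $Z_i$, and $|f_i|<a$ there. Indeed, over an algebraically closed complete non-trivially valued extension of $H$, the set $D$ becomes a finite union of open discs. The principal part belonging to each disc is bounded by $|f|_{\xi_D}$ outside that disc, by the Mittag-Leffler theorem~\cite[Section~2.2]{FP}. The bound for $f_1$ then follows from the maximum principle. This settles the case $j=0$.

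For $j>0$ we must remove the poles of $f_i\dlog\sigma$. For $y\in\bb B$, let $\cc L_y\subset\Omega^j_{H(z)}$ be spanned by the forms $g\dlog\sigma'$ with $g\in\cc O_y$ and $|g|_y<a$. If $y$ is not a closed point of $\bb A^1_H$, then $\cc L_y=\cc F_y$. Suppose that $y$ is closed, with equation $\pi$. An element of $\cc L_y$ has the form $\eta+\dlog\pi\wedge\eta'$, where $\eta,\eta'$ are regular and of seminorm $<a$ at $y$. If its residue $\eta'(y)$ vanishes, then $\eta'\in\pi\Omega+d\pi\wedge\Omega$. In that case $\dlog\pi\wedge\eta'$ is regular and has seminorm zero at $y$. Thus the elements of $\cc L_y$ with zero residue lie in $\cc F_y$.

Let $y\in\bb B$ be closed, with residue field $L=H(\alpha)$, where $\alpha=z(y)$. Let $\theta=c\dlog\sigma'\in\Omega^{j-1}_L$ with $|c|<a$. Put
\[
\Theta(y,\theta)=\Tr_{L(z)/H(z)}\big(\dlog(z-\alpha)\wedge\theta\big).
\]
This form lies in $\cc L_{y'}$ for every $y'\in\bb B$. To see this, apply Lemma~\ref{trace} with $\gamma=|c|$. If $y'$ is not closed, use the valuation $|\cdot|_{y'}$ on $H(z)$. If $y'$ is closed, use the composite of $\operatorname{ord}_{y'}$ with the absolute value of its residue field.

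To find the residues of $\Theta(y,\theta)$, lift $\theta$ to $\hat\theta\in\Omega^{j-1}_{H[s]}$. Apply the residue theorem over $H(z)$ to $\dlog\pi(s)\wedge\dlog(z-s)\wedge\hat\theta(s)$. By~\eqref{res} we get
\[
\Theta(y,\theta)\equiv\dlog\pi(z)\wedge\hat\theta(z)\pmod{\Omega^j_{H[z]}},
\]
since the residue at $s=\infty$ is polynomial in $z$. So $\Theta(y,\theta)$ has residue $\theta$ at $y$, and it is a section of $\cc F$ over $\bb B\setminus\{y\}$.

Now let $\Theta_i$ be the finite sum of the forms $\Theta(y,f_i(y)\dlog\partial_y\sigma)$ over the closed points $y\in Z_i$. Then $f_i\dlog\sigma-\Theta_i$ lies in $\cc L_y$ for all $y\in Z_i$ and has no residues there. So it is a section of $\cc F$ over $Z_i$. The form $\Theta_i$ is a section over $Z_{3-i}$. This gives the required decomposition.
\end{proof}

\begin{thm}\label{disc}
For every filtered algebra $A$ and a variable $z$ of any weight $r$, the map $E(A)\otimes_k\Omega^*_{k[z]}\to E(A[z])$ is an equivalence. Consequently,
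\[
C^j(A[z])\simeq C^j(A)[z]\oplus C^{j-1}(A)[z]\,dz .
\]
\end{thm}

\begin{proof}
By proper base change along $\cc M(A[z])\to\cc M(A)$ and Lemma~\ref{field}, we may assume that $A=H$ is a complete valued field. By Proposition~\ref{vanish}, the part of $E^j(H[z])$ of weight $a$ is $\Gamma(\bb B,\Omega^j_{<a})/\Gamma(\bb B,\Omega^j_{<a/2})$.

A global section of $\Omega^j$ is a rational form without poles on $\bb B$. Its denominator can be written as $1-g$ with $g$ of Gauss norm $<1$. So the form is a uniform limit of polynomial forms. For a polynomial form $\eta=\sum z^n\eta_n+\sum z^{n-1}dz\wedge\eta_n'$, with coefficients in $\Omega^*_H$, put
\[
\|\eta\|=\max_n r^n\max(|\eta_n|,|\eta'_n|).
\]
It remains to see that $\|\eta\|=\max_{y\in\bb B}|\eta|_y$. Clearly $|\eta|_y\leq\|\eta\|$. By Gauss's lemma, $\|g\eta\|=\|g\|\|\eta\|$ for polynomials $g$, so $\|\cdot\|$ extends to rational forms. The extension is submultiplicative and satisfies $\|dg\|\leq\|g\|$. Hence it is at most the K\"ahler seminorm at the Gauss point.
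\end{proof}

\section{The K\"unneth formula}

\begin{lem}\label{perfect}
If $\wt A$ is perfect, then $A$ is acyclic.
\end{lem}

\begin{proof}
Both $L\Omega^j_{\wt A}$ and $\omega^j$ vanish for $j>0$. Let $z$ have weight $1/2$. By Theorem~\ref{disc} and Lemma~\ref{formal},
\[
C^0(A[z^{\pm1/p^\infty}])=C^0(A)\otimes_kk[z^{\pm1/p^\infty}].
\]
So we may replace $A$ by $A[z^{\pm1/p^\infty}]$. The seminorm $\|f\|=\inf\{a:f\in A_a\}$ is power-multiplicative. The completion $\widehat A$ is therefore a perfectoid algebra over the perfectoid field $K=k((z^{1/p^\infty}))$, and it carries its spectral norm.

Put $Y=\operatorname{Spa}(\widehat A,\widehat A^\circ)$. By~\cite[Theorem~6.3]{S}, $H^0(Y,\cc O^+)=\widehat A^\circ$, and the higher cohomology of $\cc O^+$ is killed by the maximal ideal of $K^\circ$. Put $I_a=\{c\in K:|c|<a\}$. It follows that $R\Gamma(Y,I_a\cc O^+)$ is the open ball of radius $a$ in $\widehat A$. The sheaf $I_a\cc O^+/I_{a/2}\cc O^+$ is the inverse image of $\omega^0_a$ under the separation map $Y\to\cc M(A)$. Inverse image along this map preserves cohomology~\cite[Chapter~8]{H}. Thus $E^0(A)=\bar\m\otimes_\Lambda\wt A$.
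\end{proof}

\begin{dfn}
Homogeneous elements $y_1,\ldots,y_m\in\wt A$ form a \emph{$p$-basis} of $A$ if the map
\[
\wt A[x_1,\ldots,x_m]/(x_i^p-y_i)\longrightarrow\wt A,\qquad f\mapsto f^p\ \ (f\in\wt A),\quad x_i\mapsto y_i,
\]
is bijective.
\end{dfn}

Since $\Lambda$ is perfect, $p$-bases of $A$ and $B$ together give a $p$-basis of $A\otimes B$.

\begin{thm}\label{pbasis}
Every filtered algebra with a $p$-basis is acyclic.
\end{thm}

\begin{proof}
We prove that $C^j$ vanishes on all such algebras by induction on $j$. Put $z_i=x_i^p-y_i\in\wt A[x]$, choosing the weight of $x_i$ so that $z_i$ is homogeneous. Define $B$ by
\[
\wt B=\wt A[x]/(z)=\wt A^{1/p}.
\]
Then $\wt B$ is finite free over $\wt A$, and $x$ is a $p$-basis of $B$.

The surjection $\wt A[x]/(z)^n\to\wt B$ has a unique graded ring section that sends each $x_i$ to $x_i$. Indeed, for every power $q$ of $p$, the ring $\wt B$ is obtained from $\wt B^q$ by freely adjoining $q$th roots $x_i$ of the elements $x_i^q$. For large $q$, we must send $b^q$ to the $q$th power of any lift of $b$, and this is well defined. These sections are $\Lambda$-linear and compatible as $n$ varies. As $z$ is a regular sequence, they induce isomorphisms
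\[
\wt B[z]/(z)^n\cong\wt A[x]/(z)^n.
\]
Let $\wt D$ be the inverse limit of these rings, taken in each weight. It is a graded power series ring over $\wt B$. Lemma~\ref{formal}(3) gives equivalences
\[
C^j(A[x])/z\xrightarrow{\ \sim\ }C^j(D)/z\xleftarrow{\ \sim\ }C^j(B[z])/z ,
\]
compatible with the natural maps of all three terms to $C^j(B)$.

By Theorem~\ref{disc} and the induction hypothesis, $C^j(A[x])=C^j(A)[x]$ and $C^j(B[z])=C^j(B)[z]$. So the right term maps to $C^j(B)$ by an equivalence. Hence so does the left term, which means that
\[
C^j(A)\otimes_{\wt A}\wt A^{1/p}\xrightarrow{\ \sim\ }C^j(B).
\]
Iterate this and pass to the colimit. We find that $C^j(A)\otimes_{\wt A}\wt A^{1/p^\infty}$ is $C^j$ of a perfect filtered algebra, which vanishes by Lemma~\ref{perfect}. As $\wt A^{1/p^\infty}$ is faithfully flat over $\wt A$, we get $C^j(A)=0$.
\end{proof}

A finitely generated valued field need not have a $p$-basis in this sense. We remedy this with an ultrapower. Fix a non-principal ultrafilter on $\bb N$. For a valued field $H$, let $H^*$ be the filtered algebra such that $(H^*)_a$ is the ultrapower of $H_a$. Let $H^\sharp$ be the quotient of $H^*$ by the classes of sequences whose absolute values have limit zero along the ultrafilter. Then $H^\sharp$ is a valued field.

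\begin{lem}\label{ultra}
If $[H:H^p]$ is finite, then $H^\sharp$ has a $p$-basis.
\end{lem}

\begin{proof}
Put $F=H^\sharp$. We have $[F:F^p]\leq[H:H^p]$. Indeed, a linear relation over $H^p$ can be scaled so that its largest coefficient is $1$, and such relations pass to the ultrapower. By the diagonal argument, every decreasing sequence of closed balls in $F$ has a common point. So $F$ and $F^p$ are spherically complete.

A finite-dimensional normed space over a spherically complete field has an orthogonal basis. Hence $\wt F$ is a finite free graded $\wt F^p$-module. Choose a homogeneous $p$-basis of the graded field $\wt F/\m\wt F$ by adjoining one element at a time, and lift it to $y_1,\ldots,y_m\in\wt F$. By the graded Nakayama lemma, the monomials $y^\alpha$ with $0\leq\alpha_i<p$ form a basis of $\wt F$ over $\wt F^p$. As $\wt F$ is reduced, $y$ is a $p$-basis.
\end{proof}

For a variety $X$ and a locally closed subset $S\subset X^{\an}$, put $E(S)=R\Gamma_c(S,\omega)$. Given also $T\subset Y^{\an}$, let $S\boxtimes T$ be the preimage of $S\times T$ under the proper map $\pi:(X\times Y)^{\an}\to X^{\an}\times Y^{\an}$. We can now prove the main result of this section.

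\begin{thm}\label{kunneth}
For all varieties $X,Y$ and all locally closed subsets $S\subset X^{\an}$ and $T\subset Y^{\an}$, the product map
\[
E(S)\otimes_{\bar\Lambda}E(T)\longrightarrow E(S\boxtimes T)
\]
is an equivalence.
\end{thm}

\begin{proof}
By the K\"unneth formula for locally compact spaces, it suffices to show that $\omega\boxtimes_{\bar\Lambda}\omega\to R\pi_*\omega$ is an equivalence. The fibre of $\pi$ over $(x,y)$ is $\cc M(k(x)\otimes k(y))$. For filtered algebras $A,B$, put
\[
K(A,B)=\operatorname{cone}\big(E(A)\otimes_{\bar\Lambda}E(B)\to E(A\otimes B)\big).
\]
We must show that $K(H,H')=0$ for finitely generated valued fields $H,H'$.

We claim that $K(H,B)\to K(H^\sharp,B)$ is injective on cohomology for every $B$. Write $\wt{H^*}$ as a filtered colimit of finitely presented graded $\wt H$-algebras $P_i$. Each $P_i$ has a graded retraction onto $\wt H$, because finitely many equations that hold in an ultrapower hold in almost every factor. The retraction factors through the torsion-free quotient $\wt{A_i}$ of $P_i$, and $H^*$ is the colimit of the $A_i$. Thus $K(H,B)\to K(A_i,B)$ is split injective. By Lemma~\ref{formal}(1), $K(H,B)\to K(H^*,B)$ is injective on cohomology.

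Next, the only point of $\cc M(H^*)$ is the absolute value of $H^\sharp$. Hence $H^*\otimes B$ and $H^\sharp\otimes B$ have the same spectrum and the same residue fields. So $K(H^*,B)=K(H^\sharp,B)$, and the claim follows.

Applying the claim in each variable, we are reduced to showing that $K(H^\sharp,H'^\sharp)=0$. By Lemma~\ref{ultra}, the algebras $H^\sharp$, $H'^\sharp$ and $H^\sharp\otimes H'^\sharp$ have $p$-bases. They are acyclic by Theorem~\ref{pbasis}. The assertion now follows from the K\"unneth formula for $L\Omega^*$ and the equality $\m\otimes_\Lambda\m=\m$.
\end{proof}

\section{Cohomology of smooth varieties}

For a variety $X$, let $X^\circ\subset X^{\an}$ be the compact set of points whose valuation has a centre on $X$. If $X$ is proper, then $X^\circ=X^{\an}$. If $X=\spec A$, then $X^\circ=\cc M(A)$ for the trivial filtration. In the affine case we also fix generators $f_1,\ldots,f_m$ of $A$ and put
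\[
X_r=\{x\in X^{\an}:\max_i|f_i|_x\leq r\},\qquad r>1 .
\]
These compact sets contain $X^\circ$ and are cofinal among all compact subsets of $X^{\an}$.

\begin{lem}\label{weights}
Let $X\in\Sm$. Then:
\begin{enumerate}
\item $E(X^\circ)\simeq R\Gamma(X,\Omega^*)\otimes_k\bar\m$;
\item if $X$ is affine, $E(X_r)$ vanishes in all weights $c\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). A trivially filtered algebra that is \'etale over a polynomial ring has a $p$-basis, so it is acyclic by Theorem~\ref{pbasis}. By Lemma~\ref{formal}(2), every trivially filtered smooth algebra is acyclic. A finite affine open cover of $X$ gives a finite closed cover of $X^\circ$, compatibly with intersections. So the general case follows by Mayer--Vietoris.

(2). By (1), it suffices to show that $R\Gamma_c(X_r\setminus X^\circ,\omega_c)=0$. Put $L=\{\max|f_i|=r\}$. Raising absolute values to the power $s$ gives a homeomorphism
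\[
L\times(0,1]\cong X_r\setminus X^\circ.
\]
We check the vanishing on each fibre of the projection to $L$.

Fix $x\in L$. On $\{x\}\times(0,1]$ we have $\omega_c=\cc G_c/\cc G_{c/2}$. Here $\cc G_c$ is the subsheaf of the constant sheaf $\Omega^*_{k(x)}$ whose stalk at $s$ is $\{\eta:|\eta|_x^s<c\}$. Every finite-dimensional $k$-subspace of $\Omega^j_{k(x)}$ has a basis adapted to the seminorm. Since $c\leq1$, it follows that $\cc G_c$ is a filtered union of direct sums of constant sheaves on intervals $(s_0,1]$, extended by zero. Half-open intervals have no cohomology with compact supports. So $R\Gamma_c$ vanishes on $\cc G_c$, and likewise on $\cc G_{c/2}$.
\end{proof}

\begin{dfn}
For $X\in\Sm$, define a pro-object of $D(k)$ by
\[
F(X)=\plim_{S,\ a>1}E(S)_a ,
\]
where $S$ runs over the compact subsets of $X^{\an}$. The transition maps restrict to smaller subsets and multiply by the elements $\tau_b$. We have $F(X)=\bigoplus_jF^j(X)$, according to the degree of forms. The same formula defines $F(U)$ for any locally closed subset $U\subset X^{\an}$.
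\end{dfn}

By Lemma~\ref{weights}(1), $F(X)=R\Gamma(X,\Omega^*)$ when $X$ is smooth and proper.

\begin{prop}\label{motivic}
The following statements are true:
\begin{enumerate}
\item $F$ takes elementary Nisnevich squares to cartesian squares;
\item the product map $F(X)\otimes_kF(Y)\to F(X\times Y)$ is an equivalence;
\item $F(\bb A^1)=F(\spec k)=k$.
\end{enumerate}
\end{prop}

\begin{proof}
(1). First, $F$ satisfies Mayer--Vietoris for a union $U_1\cup U_2$ of open subsets of $X^{\an}$. Indeed, as $S_i$ runs over the compact subsets of $U_i$, the sets $S_1\cup S_2$ and $S_1\cap S_2$ are cofinal in $U_1\cup U_2$ and $U_1\cap U_2$.

Now let $X'\to X$ be \'etale and an isomorphism over a closed subscheme $Z$. By~\cite[Theorem~3.4.1]{B2}, the map $X'^{\an}\to X^{\an}$ is a local isomorphism of analytic spaces at each point of $Z^{\an}$. By paracompactness, some open neighbourhood $N$ of $Z^{\an}$ in $X'^{\an}$ maps isomorphically onto an open subset of $X^{\an}$. The sheaves $\omega$ correspond by Lemma~\ref{field}. The open covers
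\[
X'^{\an}=(X'\setminus Z)^{\an}\cup N,\qquad X^{\an}=(X\setminus Z)^{\an}\cup N
\]
have the same intersection $N\setminus Z^{\an}$. Comparing their Mayer--Vietoris squares proves (1).

(2). By (1), we may assume that $X$ and $Y$ are affine. Put $M=E(X_r)$ and $N=E(Y_r)$. By Theorem~\ref{kunneth}, it suffices to show that the map
\[
\plim_{a>1}M_a\otimes_kN_a\longrightarrow\plim_{a>1}(M\otimes_{\bar\Lambda}N)_a
\]
is an equivalence. By Lemma~\ref{weights}(2), $M$ and $N$ are built by shifts and colimits from free modules with generators of weight $\geq1$. Hence $M\otimes_\Lambda N\to M\otimes_{\bar\Lambda}N$ is an equivalence in weights $a<2$, and
\[
(M\otimes_\Lambda N)_a=\operatorname*{colim}_{b,c\geq1,\ bc\leq a}M_b\otimes_kN_c .
\]
This gives maps $(M\otimes_\Lambda N)_a\to M_a\otimes_kN_a\to(M\otimes_\Lambda N)_{a^2}$. Their composites in either order are transition maps. So they define mutually inverse maps of pro-objects.

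(3). By Theorem~\ref{disc}, $E(\bb A^1_r)=\bar\m\otimes_k\Omega^*_{k[z]}$, where $z$ and $dz$ have weight $r$. In weights $1<a\leq\min(2,r)$ only the constants remain.
\end{proof}

A pro-object of the derived category of a ring is \emph{pro-perfect} if it is equivalent to a pro-system of perfect complexes. This holds for $M$ if and only if the exact functor $\Map(M,-)$ preserves direct sums.

\begin{prop}\label{properfect}
The pro-object $F(X)$ is pro-perfect for every $X\in\Sm$.
\end{prop}

\begin{proof}
By Proposition~\ref{motivic}, $F$ extends to motivic spaces, taking colimits to limits. Suppose that $Y\subset\bb A^N$ is smooth and closed, with trivial normal bundle. By homotopy purity~\cite[Theorem~3.2.23]{MV} and the K\"unneth formula, the fibre of $F(\bb A^N)\to F(\bb A^N\setminus Y)$ is a shift of $F(Y)$. Using Mayer--Vietoris, we may therefore assume that $X$ is an affine open subset of $\bb A^N$. In this case we use the classical argument with the class of the diagonal.

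Let $i:Z\to Y$ be a smooth divisor in a smooth variety, with local equation $g$. Put $\Omega_<(\log Z)=\Omega_<+\dlog g\wedge\Omega_<$. As in the proof of Proposition~\ref{vanish}, the residue sequence
\[
0\to\Omega_{Y,<}\to\Omega_{Y,<}(\log Z)\to i_*\Omega_{Z,<}\to0
\]
is exact. It stays exact modulo $\tau$, and so it defines a Gysin map $i_*\omega_Z\to\omega_Y[1]$. This map is linear over $\omega_Y$ and commutes with transversal restriction.

Put $P=(\bb P^1)^N$. Let $\Delta:X\to X\times P$ be the graph of the inclusion; it is cut out by the equations $y_i=x_i$. Composing $N$ Gysin maps, we obtain a linear map $\Delta_!:\Delta_*\omega_X\to\omega_{X\times P}[N]$.

Let $S\subset X^{\an}$ be compact. Choose $S\subset T\subset S'\subset X^{\an}$ with $T$ open and $S'$ compact. Fix $1<b<2$ and let $e$ be the function $1$ placed in weight $b$. We get a class
\[
\delta=\Delta_!(e)\in H^NE(S\boxtimes T)_b .
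\]
For every $\alpha\in H^*E(S')_a$, linearity of $\Delta_!$ gives
\begin{equation}\label{diag}
\delta\cup\mathrm{pr}_1^*\alpha=\delta\cup\mathrm{pr}_2^*\alpha .
\end{equation}
By Lemma~\ref{weights}(1), projection onto $H^N(P,\Omega^N)$ defines a map
\[
\textstyle\int:E(T)\to E(P^{\an})\to\bar\m[-N]\to\bar\Lambda[-N].
\]
We identify $E(S\boxtimes T)$ with $E(S)\otimes_{\bar\Lambda}E(T)$ by Theorem~\ref{kunneth}, and we apply $1\otimes\int$ to~\eqref{diag}.

Up to sign, the image of $\delta$ in $E(S\boxtimes P^{\an})$ is the product of the classes of the divisors $y_i=x_i$, each taken in weight $b^{1/N}$. The form $\dlog(y_i-x_i)$ shows that these are also the classes of the divisors $y_i=\infty$. The latter are represented by the \v Cech cocycles $\pm\dlog y_i$, whose product generates $H^N(P,\Omega^N)$. So the left side of~\eqref{diag} becomes $\pm\tau_b\,\alpha|_S$.

On the other hand, $E(S)$ is a filtered colimit of perfect graded $\bar\Lambda$-complexes. So $\delta$ comes from $K\otimes_{\bar\Lambda}E(T)$ for some perfect complex $K$ mapping to $E(S)$. The right side of~\eqref{diag} then becomes an element in the image of $H^*(K)_{ab}$. This space is finite-dimensional and does not depend on $\alpha$.

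Thus the transition map $E(S')_a\to E(S)_{ab}$ has finite rank on cohomology, and hence factors through a perfect complex over $k$. Since $S$ is arbitrary and $a,b$ are arbitrarily close to $1$, the pro-object $F(X)$ is pro-perfect.
\end{proof}

\section{Realizing stable motivic homotopy theory $SH(k)$}

Let $\mathrm{Cr}_n(A)$ be the derived crystalline cohomology of a $k$-algebra $A$ over $W_n$; see~\cite[Section~8]{BMS}. It is an $E_\infty$-algebra, left Kan extended from polynomial algebras, and it equals $R\Gamma_{\crys}(A/W_n)$ when $A$ is smooth. We have $\mathrm{Cr}_{n+1}(A)\otimes_{W_{n+1}}W_n=\mathrm{Cr}_n(A)$. The algebra $\mathrm{Cr}_1(A)$ has an exhaustive multiplicative conjugate filtration, whose graded pieces are the Frobenius twists of $L\Omega^j_A[-j]$.

These constructions respect gradings, as one sees by using graded liftings and graded divided power envelopes. The Frobenius twist raises weights to the $p$th power. Since $\Lambda$ is perfect, $\mathrm{Cr}_n(\Lambda)=\bigoplus_{a\geq1}W_n\tau_a$.

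\begin{dfn}
For $X\in\Sm$, let $\cc R$ be the sheaf of graded $\Lambda$-algebras on $X^{\an}$ whose sections of weight $a$ are the sections $f$ of $\cc O$ with $|f|\leq a$ at every point. Let $\cc W_n$ be the complex of sheaves associated with $\mathrm{Cr}_n(\cc R)/\tau^p$. Put
\[
G_n(X)=\plim_{S,\ a>1}R\Gamma(S,\cc W_n)_a\in\Pro(D(W_n)),
\]
where $S$ runs over the compact subsets of $X^{\an}$.
\end{dfn}

A graded $\mathrm{Cr}_n(\Lambda)$-algebra is a lax symmetric monoidal functor from the ordered group $\bb R_+$ to $D(W_n)$. The pro-object $\plim_{a>1}a$ is a commutative algebra in $\Pro(\bb R_+)$. Hence $G_n$ is a presheaf of commutative algebras in $\Pro(D(W_n))$, and $G_{n+1}\otimes_{W_{n+1}}W_n=G_n$.

\begin{lem}\label{conj}
The presheaf $G_1$ has a multiplicative filtration, finite on each $X$, whose graded pieces are the Frobenius twists of $F^j[-j]$.
\end{lem}

\begin{proof}
Filter $\cc O_x$ by the seminorm $|\cdot|_x$. The stalk $\cc R_x$ lies between $\m\wt{\cc O_x}$ and $\wt{\cc O_x}$. So the inclusion $\cc R_x\to\wt{\cc O_x}$ is an almost isomorphism with respect to $\m$. Such a map induces an equivalence on $\m\otimes_\Lambda L\Omega^j$~\cite[Sections~2.5 and~8.1]{GR}. Moreover, $\wt{\cc O_x}/\tau=\wt{k(x)}/\tau$. By Lemma~\ref{field}, we obtain $\bar\m\otimes_\Lambda L\Omega^j_{\cc R}\simeq\omega^j$.

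Frobenius identifies $\Lambda/\tau$ with $\Lambda/\tau^p$. So the graded pieces of the conjugate filtration on $\m\otimes_\Lambda\cc W_1$ are the Frobenius twists of $\omega^j[-j]$. They vanish for $j>\dim X$. Finally, the functor $M\mapsto\plim_{a>1}M_a$ is unchanged if we tensor $M$ with $\m$ or raise its weights to the $p$th power.
\end{proof}

Let $\widehat D(W)=\lim_nD(W_n)$ be the $p$-complete derived category, with its completed tensor product $\widehat\otimes$. We write $M^\vee=R\!\operatorname{Hom}_W(M,W)$. We now come to the main result of the paper.

\begin{thm}\label{main}
Let $k$ be a perfect field of characteristic $p>0$. There is a symmetric monoidal colimit preserving functor
\[
R:SH(k)\longrightarrow\widehat D(W),
\]
together with a natural multiplicative map
\[
R(\Sigma^\infty X_+)^\vee\longrightarrow R\Gamma_{\crys}(X/W),\qquad X\in\Sm,
\]
which is an equivalence whenever $X$ is proper.
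\end{thm}

\begin{proof}
The module $W_n$ is a finite extension of copies of $k$. Hence a map in $\Pro(D(W_n))$ is an equivalence if it becomes one after tensoring with $k$. By Lemma~\ref{conj} and Proposition~\ref{motivic}, $G_n$ satisfies Nisnevich descent and the K\"unneth formula, and $G_n(\bb A^1)=G_n(\spec k)=W_n$. In particular, $G_n$ is homotopy invariant.

By Lemma~\ref{conj} and Proposition~\ref{properfect}, the functor $\Map(G_n(X),-)$ preserves direct sums of complexes coming from $D(k)$. Every object of $D(W_n)$ has a functorial filtration of length $n$ by such complexes, and this filtration commutes with direct sums. So $G_n(X)$ is pro-perfect.

Duality of perfect complexes gives a symmetric monoidal anti-equivalence between pro-perfect objects and $D(W_n)$, compatible with change of $n$. Dualizing $G_n$ and passing to the limit over $n$, we obtain a symmetric monoidal functor $\Sm\to\widehat D(W)$. It is homotopy invariant, it takes the empty scheme to zero, and it takes Nisnevich squares to pushouts.

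If $X=\spec A$, the elements of $A$ define sections of $\cc R$ near $X^\circ$ in every weight $a>1$. More precisely, let $\cc R^\circ$ be the sheaf on $X^\circ$ defined as $\cc R$ is, but with the inequality $|f|\leq a$ imposed only at points of $X^\circ$. The map $\cc R|_{X^\circ}\to\cc R^\circ$ is an almost isomorphism, and $A$ maps to the sections of $\cc R^\circ$ of weight $1$. As in Lemma~\ref{conj}, we may replace $\cc R|_{X^\circ}$ by $\cc R^\circ$. This gives a natural map of algebras
\[
R\Gamma_{\crys}(X/W_n)\longrightarrow\plim_{a>1}R\Gamma(X^\circ,\cc W_n)_a .
\]
It is an equivalence by Lemma~\ref{weights}(1) and the conjugate filtration. Both sides satisfy Zariski descent, so the equivalence extends to all $X\in\Sm$. Restriction to $X^\circ$ now gives a natural map of algebras $G_n(X)\to R\Gamma_{\crys}(X/W_n)$. For proper $X$ it is an equivalence, because $X^\circ=X^{\an}$. Taking limits gives the map in the statement.

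In particular, our functor sends $(\bb P^1,\infty)$ to the invertible object $W[2]$. By Robalo's theorem~\cite[Corollary~2.39]{Ro}, $SH(k)$ is the universal stable presentably symmetric monoidal category that receives a functor from $\Sm$ with all these properties. Hence the functor extends uniquely to $SH(k)$.
\end{proof}

For a variety $f:X\to\spec k$, define $R\Gamma_c(X,W)=R(f_!\mathbf 1)$, where $f_!$ is the exceptional direct image on $SH$. For smooth $X$, define $R\Gamma(X,W)=R(\Sigma^\infty X_+)^\vee$.

\begin{cor}\label{theory}
The following statements are true:
\begin{enumerate}
\item for all varieties $X,Y$ one has
\[
R\Gamma_c(X,W)\mathbin{\widehat\otimes}R\Gamma_c(Y,W)\simeq R\Gamma_c(X\times Y,W);
\]
\item for every closed subvariety $Z\subset X$ there is an exact triangle
\[
R\Gamma_c(X\setminus Z,W)\to R\Gamma_c(X,W)\to R\Gamma_c(Z,W);
\]
\item $R\Gamma(-,W)$ is represented by an oriented commutative ring spectrum in $SH(k)$, and for smooth $X$ of pure dimension $d$ one has
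\[
R\Gamma(X,W)\simeq R\Gamma_c(X,W)^\vee[-2d];
\]
\item for smooth proper $X$ both theories equal $R\Gamma_{\crys}(X/W)$.
\end{enumerate}
\end{cor}

\begin{proof}
Statements (1) and (2) hold for the objects $f_!\mathbf 1$ in $SH(k)$ by the six functor formalism~\cite{CD}. They are preserved by $R$.

For (3), the right adjoint of $R$ takes $W$ to a commutative ring spectrum representing $M\mapsto R(M)^\vee$. The crystalline classes $c_1(\cc O(1))$ on the spaces $\bb P^n$ orient this spectrum. For smooth $X$, the object $f_!\mathbf 1$ is the Thom spectrum of the negative tangent bundle. The stated equivalence is the Thom isomorphism.

For (4), use Theorem~\ref{main} and the fact that $f_!\mathbf 1$ is dual to $\Sigma^\infty X_+$ when $X$ is smooth and proper.
\end{proof}

Since $R/p$ takes values in complexes of vector spaces, the compact objects killed by $R/p$ form a prime thick tensor ideal which does not contain the mod $p$ Moore spectrum. Our last result is the finiteness statement mentioned in the introduction.

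\begin{cor}\label{lattice}
Let $M\in SH(k)$ be compact. There is an $m$ such that $p^mH^*R(M)$ is a finitely generated $W$-module. In particular, for every variety $X$ the torsion of $H^*_c(X,W)$ has bounded exponent, and the quotient by the torsion is free of finite rank. If $M$ is dualizable, then $R(M)$ is a perfect complex.
\end{cor}

\begin{proof}
The last statement holds because the dualizable objects of $\widehat D(W)$ are the perfect complexes.

By~\cite[Appendix~B]{LYZ} and~\cite[Section~2.4]{BD}, $SH(k)[1/p]$ is generated by the images of twists of Thom spectra over smooth projective varieties. These spectra are dualizable in $SH(k)$. So $M[1/p]$ is a filtered colimit of dualizable objects of $SH(k)$, and the map $M\to M[1/p]$ factors through one of them, say $K$. Both $M$ and $K$ are compact. Hence $p^m\mathrm{id}_M$ factors through $K$ for some $m$. Therefore multiplication by $p^m$ on $R(M)$ factors through the perfect complex $R(K)$. Finally, $f_!\mathbf 1$ is compact for every variety~\cite[Section~4.2]{CD}.
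\end{proof}

\begin{thebibliography}{99}

\bibitem{AHI} T. Annala, M. Hoyois, R. Iwasa, Atiyah duality for motivic spectra, arXiv:2403.01561.

\bibitem{BH} T. Bachmann, M. J. Hopkins, Motivic Eilenberg--Mac Lane spaces at the characteristic, arXiv:2611.02320.

\bibitem{BT} H. Bass, J. Tate, The Milnor ring of a global field, in Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973.

\bibitem{B1} V. Berkovich, Spectral theory and analytic geometry over non-Archimedean fields, Amer. Math. Soc., 1990.

\bibitem{B2} V. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, Publ. Math. IH\'ES 78 (1993).

\bibitem{BMS} B. Bhatt, M. Morrow, P. Scholze, Topological Hochschild homology and integral $p$-adic Hodge theory, Publ. Math. IH\'ES 129 (2019).

\bibitem{BD} M. Bondarko, F. D\'eglise, Dimensional homotopy $t$-structures in motivic homotopy theory, Adv. Math. 311 (2017).

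\bibitem{CD} D.-C. Cisinski, F. D\'eglise, Triangulated categories of mixed motives, Springer, 2019.

\bibitem{ESS} V. Ertl, A. Shiho, J. Sprang, Integral $p$-adic cohomology theories of open and singular varieties, arXiv:2105.11009.

\bibitem{FP} J. Fresnel, M. van der Put, Rigid analytic geometry and its applications, Birkh\"auser, 2004.

\bibitem{GR} O. Gabber, L. Ramero, Almost ring theory, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{G} G. Garkusha, Correspondences and stable homotopy theory, Trans. London Math. Soc. 10 (2023).

\bibitem{H} R. Huber, \'Etale cohomology of rigid analytic varieties and adic spaces, Vieweg, 1996.

\bibitem{JK} F. Jahnke, K. Kartas, Beyond the Fontaine--Wintenberger theorem, J. Amer. Math. Soc. 38 (2025).

\bibitem{K} E. Kunz, K\"ahler differentials, Vieweg, 1986.

\bibitem{LYZ} M. Levine, Y. Yang, G. Zhao, Algebraic elliptic cohomology theory and flops I, with an appendix by J. Riou, Math. Ann. 375 (2019).

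\bibitem{Me} A. Merici, A motivic integral $p$-adic cohomology, arXiv:2211.14303.

\bibitem{MRS} A. Merici, K. R\"ulling, S. Saito, Birational and $\mathbf A^1$-invariant lattices in the cohomology of the structure sheaf over non-archimedean fields, arXiv:2605.22046.

\bibitem{MV} F. Morel, V. Voevodsky, $\mathbf A^1$-homotopy theory of schemes, Publ. Math. IH\'ES 90 (1999).

\bibitem{P} M. van der Put, Cohomology on affinoid spaces, Compositio Math. 45 (1982).

\bibitem{Ro} M. Robalo, $K$-theory and the bridge from motives to noncommutative motives, Adv. Math. 269 (2015).

\bibitem{Ru} K. R\"ulling, The generalized de Rham--Witt complex over a field is a complex of zero-cycles, J. Algebraic Geom. 16 (2007).

\bibitem{S} P. Scholze, Perfectoid spaces, Publ. Math. IH\'ES 116 (2012).

\bibitem{T} M. Temkin, Metrization of differential pluriforms on Berkovich analytic spaces, in Nonarchimedean and tropical geometry, Springer, 2016.

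\bibitem{Z} M. Zargar, Comparison of stable homotopy categories and a generalized Suslin--Voevodsky theorem, arXiv:1705.03575.

\end{thebibliography}

\end{document}
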